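\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[numbers]{natbib}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Rem}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PH}{\mathcal{P}}
\newcommand{\dv}{\operatorname{div}}

\title[Partial regularity for Mean Field Games]{Partial regularity for Mean Field Games with local couplings of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider second order Mean Field Games whose Hamiltonian grows like $|p|^\gamma$, $1<\gamma\le2$, and depends on the pointwise value of the density. In any dimension, and however fast the coupling grows, we prove that there is a weak solution which is $C^\infty$ outside a closed polar set. Almost surely, a player never meets this set. For a coupling of order $m^\alpha$, the singular set is exactly the set of points near which the value function is unbounded, and its parabolic codimension is at least $\frac{\gamma}{\gamma-1}(1+\frac1\alpha)$. Monotonicity increases this bound by two.
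\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
The subject of this paper is the smoothness of equilibria of Mean Field Games (MFG) with a local coupling. It has three parts. The first one contains a local bound on the density, whose constants do not depend on the coupling. In the second one we deduce a partial regularity theorem with no growth condition on the coupling. The third one describes the singular set when the growth is polynomial. We begin with the problem and its history.\\

In the theory of Lasry and Lions \citep{LL06,LL07}, an equilibrium on the torus $\T^d$ is a solution of
\begin{equation}\label{MFG}
\begin{cases}
-\partial_t u-\Delta u+H(x,\nabla u,m)=0 \text{ in }(0,T)\times\T^d;\\
\partial_t m-\Delta m-\dv(D_pH(x,\nabla u,m)m)=0 \text{ in }(0,T)\times\T^d;\\
u(T)=u_T;\ m(0)=m_0\text{ in }\T^d.
\end{cases}
\end{equation}
The coupling is local when the last argument of $H$ is the number $m(t,x)$. The model case is $H=H_0(x,p)-F(m)$, with $F$ increasing and $H_0$ convex of order $|p|^\gamma$. We write $\gamma'=\gamma/(\gamma-1)$.

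Bertucci, Lasry and Lions \citep{BLL} showed on finite state master equations that monotonicity can yield regularity as well as uniqueness. For (\ref{MFG}) with a local coupling, regularity is much less well understood than uniqueness. In the model case, weak solutions exist and are unique under general assumptions, by the works of Porretta \citep{Por15} and of Cardaliaguet, Graber, Porretta and Tonon \citep{CGPT}. They are smooth when $H_0=|p|^2/2$, thanks to the Hopf-Cole transform \citep{CLLP}. For general Hamiltonians with $1+\frac1{d+1}<\gamma\le2$ and $F(m)=m^\alpha$, Cirant and Goffi \citep{CG}, improving on \citep{GPS}, proved smoothness when $d\le2$ or
\begin{equation}\label{CGrange}
\alpha<\frac{\gamma'}{d-2}\,\frac{d}{d+2-\gamma'},
\end{equation}
and asked what happens for larger $\alpha$. We refer to \citep{GP,Gof,Kong} for the stationary problem and for recent results. These works obtain smoothness from global estimates. To our knowledge, beyond the range of such estimates, the solution was not known to be smooth on any open set.\\

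We prove the following, for $1<\gamma\le2$ and every $d\geq1$. Here $\PH^s$ is the parabolic Hausdorff measure, for which space-time has dimension $d+2$.
\begin{itemize}
\item For a coupling of \emph{arbitrary} growth, (\ref{MFG}) has a weak solution which is $C^\infty$ outside a closed polar set $\Sigma$. The trajectories of the players avoid $\Sigma$ almost surely (Theorem \ref{main}). The Hamiltonian need not be separated, and no monotonicity condition is required.
\item For a coupling of order $m^\alpha$, $\PH^{d+2-\gamma'(1+1/\alpha)}(\Sigma)=0$, and $\Sigma$ is the set of points near which $u$ is unbounded (Theorems \ref{poly} and \ref{value}).
\item Under a strict form of the uniqueness condition of Lions discussed in \citep{BLL}, $\PH^{d-\gamma'(1+1/\alpha)}(\Sigma)=0$ (Theorem \ref{mono}).
\end{itemize}
These results are interior in time. We do not decide here whether $\Sigma$ is always empty for convex Hamiltonians, and we treat neither $\gamma>2$ nor a common noise.\\

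The general scheme is that of Caffarelli, Kohn and Nirenberg \citep{CKN}: a local energy inequality gives boundedness near the points where some scale invariant quantities are small. The difficulty is that localizing the energy identity of \citep{LL07} produces the term $mu^\gamma$, while the coupling is only known to be integrable. We bound $u^\gamma$ pointwise by the convolution of the coupling with a fixed integrable kernel, and conclude by a rearrangement inequality. Bounds on subsolutions of coercive Hamilton-Jacobi equations by $L^q$ norms of the right hand side were obtained in \citep{CS,Car,CGPT}, and we borrow from this literature the idea of averaging over a family of trajectories.

\section{A local bound on the density}
\subsection{Formulation of the problem}
In the whole paper $u_T$ is smooth, $m_0$ is a smooth positive probability density, and $H$ is smooth on $\T^d\times\R^d\times(0,\infty)$. We always assume the following hypothesis $(H1)$: there are $\gamma\in(1,2]$, $c_0\in(0,1]$, $C_0\geq0$ and a continuous nondecreasing function $F:[0,\infty)\to[0,\infty)$ such that
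\begin{itemize}
\item $H\geq c_0|p|^\gamma-F(m)-C_0$;
\item $D_pH\cdot p-H\geq c_0\big(|p|^\gamma+|D_pH|^{\gamma'}+F(m)\big)-C_0$.
\end{itemize}
It holds for instance if $H=H_0(p)+V(x)-F(m)$, where $H_0=(1+|p|^2)^{\gamma/2}$ or $H_0$ is uniformly convex with bounded Hessian, whatever the growth of $F$. Subtracting $2C_0$ from $H$ only adds $2C_0(T-t)$ to $u$. If we also replace $F$ by $F+3C_0$ and $c_0$ by $c_0/3$, we are reduced to $C_0=0$. We assume from now on that $C_0=0$ and $u_T\geq0$.\\

For $z=(t,x)$ we set $Q_r(z)=(t-r^2,t+r^2)\times B_r(x)$ and $Q_r^+(z)=(t+\frac{r^2}4,t+\frac{r^2}2)\times B_{r/2}(x)$. The center is omitted when it is clear. We say that $(u,m,b,F)$ is \emph{admissible} in a cylinder if $u\geq0$, $m>0$ and the vector field $b$ are smooth on its closure, $F\geq0$ is continuous and nondecreasing, and, with
\[
f=F(m),\qquad \ell=|\nabla u|^\gamma+|b|^{\gamma'}+f,
\]
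we have
\begin{align}
\partial_tm-\Delta m&=\dv(mb);\label{S1}\\
-\partial_tu-\Delta u+c_0|\nabla u|^\gamma&\le f;\label{S2}\\
-\partial_tu-\Delta u+b\cdot\nabla u&\geq c_0\ell.\label{S3}
\end{align}
A classical solution of (\ref{MFG}) is admissible with $b=D_pH$, since (\ref{S3}) and the maximum principle give $u\geq0$. By Young's inequality, there is $C_1\geq1$ such that
\begin{equation}\label{S4}
-\partial_tu-\Delta u+C_1|\nabla u|^\gamma\geq\tfrac{c_0}2\ell.
\end{equation}
Hence the concave function $\psi(s)=(1-e^{-C_1s})/C_1$ satisfies
\begin{equation}\label{S5}
(-\partial_t-\Delta)\psi(u)\geq\tfrac{c_0}2\psi'(u)\ell-C_1\mathbf 1_{\gamma<2}.
\end{equation}
If $(u,m,b,F)$ is admissible in $Q_r$, $a\le\inf_{Q_r}u$ and $M>0$, then
\begin{equation}\label{scaling}
r^{\gamma'-2}\big(u(r^2t,rx)-a\big),\quad M^{-1}m(r^2t,rx),\quad rb(r^2t,rx),\quad r^{\gamma'}F(M\,\cdot)
\end{equation}
is admissible in $Q_1$. In this section the constants depend only on $d,\gamma,c_0$ and on the parameters we indicate. They never depend on $F$. We denote by $\Gamma$ the heat kernel and set $\check\Gamma(t,x)=\Gamma(-t,x)$ and $\sigma=\frac{d+3}{d+2}$. The facts we need on the heat equation are collected in Lemma \ref{heat} in the appendix.

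\subsection{A local energy inequality}
Let $(u,m,b,F)$ be admissible in $Q_1$. We extend $f$ by zero outside $Q_1$ and set
\[
I=\iint_{Q_1}(u+f),\qquad E=\iint_{Q_1}m\ell.
\]
Testing (\ref{S2}) with cut-off functions bounds the first two terms of
\begin{equation}\label{basic}
\sup_{|t|\le7/8}\int_{B_{7/8}}u+\iint_{Q_{7/8}}|\nabla u|^\gamma+\iint_{Q_{3/4}}|\nabla u|\le CI.
\end{equation}
The bound on the third one follows from Lemma \ref{heat}(b), because $|\partial_tu+\Delta u|\le f+C_1|\nabla u|^\gamma$.

\begin{Lemma}\label{kernel}
There is a nonnegative $G\in L^1(\R^{1+d})$ such that, whenever $I\le1$,
\begin{equation}\label{pointwise}
u+u^\gamma\le CI+G*f\quad\text{in }Q_{3/4}.
\end{equation}
Consequently, if $I\le1$, then for every $\delta>0$
\begin{equation}\label{mu}
\iint_{Q_{3/4}}m(u+u^\gamma)\le\delta E+C_\delta I\iint_{Q_1}m.
\end{equation}
\end{Lemma}
\begin{proof}
Lemma \ref{heat}(a) gives $u\le CI+(\check\Gamma\mathbf 1_{|t|\le2})*f$ in $Q_{3/4}$. This proves (\ref{pointwise}) at the points where $u$ is below a fixed constant, so only large values of $u$ remain to be treated.

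Fix $(t_0,x_0)\in Q_{3/4}$, $0<\tau\le1/4$ and $A>0$ with $A\tau\le1$. For $s=t-t_0\in(0,\tau)$, let $\rho(s,\cdot)$ be the Gaussian density with mean $x_0$ and covariance $(2s+A^2s^2)Id$. Then
\[
\partial_s\rho-\Delta\rho=A^2s\Delta\rho,\qquad\int\rho\,|A^2s\nabla\log\rho|^{\gamma'}dx\le CA^{\gamma'},\qquad\rho(\tau,\cdot)\le C(A\tau)^{-d}.
\]
Let $\zeta(x)$ be a cut-off function equal to $1$ on $B_{4/5}$ and supported in $B_{7/8}$. We multiply (\ref{S2}) by $\rho\zeta$ and integrate over $0<s<\tau$:
\[
\begin{aligned}
u(t_0,x_0)\le{}&\int u\rho\zeta\Big|_{s=\tau}+\iint f\rho+\iint\zeta\big(A^2s\nabla\rho\cdot\nabla u-c_0\rho|\nabla u|^\gamma\big)\\
&+\iint u\big((2+A^2s)\nabla\rho\cdot\nabla\zeta+\rho\Delta\zeta\big).
\end{aligned}
\]
The first term is at most $C(A\tau)^{-d}$ by (\ref{basic}). The third one is at most $C\tau A^{\gamma'}$ by Young's inequality. On the support of $\nabla\zeta$, the functions $\rho$ and $\nabla\rho$ are bounded independently of the covariance, so the last term is at most $C(\tau+A^2\tau^2)\le C$.

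For $\lambda=2^j$ with $j\geq j_0$ large enough, we choose $\tau=\lambda^{1-\gamma-\gamma/d}$ and $A\tau=\lambda^{-1/d}$. Then $(A\tau)^{-d}=\tau A^{\gamma'}=\lambda$, and we have shown that
\[
u\le C'\lambda+\lambda^{1-\gamma-\gamma/d}\,P_j*f\quad\text{in }Q_{3/4},
\]
where $P_j$ is a probability density on $\R^{1+d}$ which does not depend on the point. Where $2C'\lambda\le u<4C'\lambda$, this yields $u+u^\gamma\le C\lambda^{-\gamma/d}P_j*f$. Thus (\ref{pointwise}) holds with $G=C\check\Gamma\mathbf 1_{|t|\le2}+C\sum_{j\geq j_0}2^{-j\gamma/d}P_j$.

Since $F$ is nondecreasing, $m(z)f(z')\le m(z)f(z)+m(z')f(z')$ for all $z,z'\in Q_1$. Writing $G=\min(G,L)+(G-L)_+$, we get
\[
\iint_{Q_1}m\,(G*f)\le L\iint_{Q_1}m\iint_{Q_1}f+2\|(G-L)_+\|_{L^1}\iint_{Q_1}mf,
\]
and (\ref{mu}) follows by taking $L$ large.
\end{proof}

The next estimate concerns the Fokker-Planck equation alone. It is important that it is linear in $E$.

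\begin{Lemma}\label{tail}
For every $\delta>0$ there is $L$ such that, if $\iint_{Q_1}m\le1$, then
\[
\iint_{Q_{3/4}}(m-L)_+\le\delta E.
\]
\end{Lemma}
\begin{proof}
We may assume that $E\le1/\delta$, and we let the constants depend on $\delta$. Let us call an exponent $\kappa\in(0,1]$ good if for every $s<1$ there are constants $L_0$ and $C$ such that $\|(m-L_0)_+\|_{L^\sigma(Q_s)}\le CE^\kappa$. Since $\|mb\|_{L^1}\le E^{1/\gamma'}$, Lemma \ref{heat}(a) shows that $1/\gamma'$ is good.

Let $\kappa$ be good and let $S=Q_s\cap\{m>L_0+1\}$. On $S$ we have $m\le C(m-L_0)^\sigma$, hence $\iint_Sm\le CE^{\kappa\sigma}$. Take a smooth convex function $\beta$ with $\beta=0$ on $[0,L_0+1]$ and $\beta'=1$ on $[L_0+2,\infty)$. By (\ref{S1}),
\[
\begin{aligned}
(\partial_t-\Delta)\beta(m)&=\dv(\beta'(m)mb)-\beta''(m)\big(|\nabla m|^2+mb\cdot\nabla m\big)\\
&\le\dv(\beta'(m)mb)+\tfrac14\beta''(m)m^2|b|^2.
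\end{aligned}
\]
As $\gamma'\geq2$, the functions $\beta(m)$, $\beta'(m)m|b|$ and $\beta''(m)m^2|b|^2$ are bounded in $Q_s$ by $Cm(1+|b|^{\gamma'})\mathbf 1_S$. By Lemma \ref{heat}(a), the $L^\sigma$ norm of $\beta(m)$ on a smaller cylinder is at most $C(E^{\kappa\sigma}+E)$. So $\min(\kappa\sigma,1)$ is good.

After finitely many steps we find that $1$ is good. Then for $L>L_0$,
\[
\iint_{Q_{3/4}}(m-L)_+\le(L-L_0)^{1-\sigma}\iint_{Q_{3/4}}(m-L_0)_+^\sigma\le C(L-L_0)^{1-\sigma}E.\qedhere
\]
\end{proof}

\begin{Lemma}\label{cacc}
If $I\le1$ and $\iint_{Q_1}m\le1$, then for every $\delta>0$
\[
\iint_{Q_{1/2}}m\ell\le\delta E+C_\delta I.
\]
\end{Lemma}
\begin{proof}
Let $\eta$ be a cut-off function equal to $1$ on $Q_{1/2}$ and supported in $Q_{3/4}$. We multiply (\ref{S3}) by $m\eta$ and test (\ref{S1}) with $u\eta$:
\begin{equation}\label{locen}
c_0\iint\eta m\ell\le\iint mu(\partial_t\eta+\Delta\eta-b\cdot\nabla\eta)+2m\nabla u\cdot\nabla\eta.
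\end{equation}
For any $\delta'>0$ and $L>0$,
\[
mu|b|+m|\nabla u|\le\delta'm\ell+C_{\delta'}\big(mu^\gamma+(m-L)_+\big)+L|\nabla u|.
\]
We first take $\delta'$ small with respect to $\delta$. We then apply Lemmas \ref{kernel} and \ref{tail} with a parameter which is small with respect to $\delta/(1+C_{\delta'})$. This fixes $L$, and the last term is handled by (\ref{basic}).
\end{proof}

\subsection{From one scale to the next}
Around a given point we define
\[
M(r)=\fint_{Q_r}m,\qquad N(r)=r^{\gamma'}\fint_{Q_r}f,\qquad E(r)=r^{\gamma'}\fint_{Q_r}m\ell.
\]
The oscillation of $u$ cannot be controlled by $N$. We therefore remove the potential $V_r=\check\Gamma*(f\mathbf 1_{Q_r})$ from the supremum, and set
\[
\omega(r)=r^{\gamma'-2}\Big(\sup_{Q_{r/2}}(u-V_r)-\inf_{Q_{r/2}}u\Big)_+.
\]
The function $(u-V_r)_+\le u$ is a subsolution of the backward heat equation in $Q_r$, and $\fint_{Q_r}V_r\le Cr^2\fint_{Q_r}f$. Thus
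\begin{equation}\label{omega}
\omega(r)\le Cr^{\gamma'-2}\fint_{Q_r}u,\qquad r^{\gamma'-2}\fint_{Q_{r/2}}\Big(u-\inf_{Q_{r/2}}u\Big)\le\omega(r)+CN(r).
\end{equation}
Given $r_0$, we write $r_j=4^{-j}r_0$, $M_j=M(r_j)$, and similarly $N_j$, $E_j$, $\omega_j$.

\begin{Prop}\label{scales}
There are $c_1,\epsilon_0\in(0,1)$ and $C_2\geq1$ such that, for every quadruple admissible in $Q_{r_0}$ and every $j\geq0$,
\begin{align}
\omega_{j+1}&\le\omega_j-c_1\min(\omega_j,1)+C_2N_j;\label{A}\\
E_{j+1}&\le\tfrac12E_j+C_2M_j(\omega_j+N_j)\quad\text{if }\omega_j+N_j<\epsilon_0;\label{B}\\
M_{j+1}&\le C_2M_0+C_2\sum_{i=0}^jM_i^{1/\gamma}E_i^{1/\gamma'}.\label{C}
\end{align}
\end{Prop}
\begin{proof}
\textit{Proof of (\ref{A}).} By scaling we may assume that $r_j=2$. Set
\[
a=\inf_{Q_1}u,\qquad \bar a=\sup_{Q_1}(u-V_2),\qquad O=\sup_{Q_{1/4}}(u-V_2)-\inf_{Q_{1/4}}u\le\bar a-a.
\]
On $Q_{1/4}$ we have $V_2-V_{1/2}\le CN_j$, so $\omega_{j+1}\le2^{2-\gamma'}O_++CN_j\le4^{2-\gamma'}\omega_j+CN_j$. This is enough if $\gamma<2$ or $\omega_j=0$.

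Let $\gamma=2$ and $\omega_j=\bar a-a>0$. By (\ref{S2}) and (\ref{S5}), $v_1=\bar a-u+V_2$ and $v_2=\psi(u-a)$ are nonnegative supersolutions of the backward heat equation in $Q_1$. Since $v_1+u-a\geq\omega_j$, we have $v_1+v_2\geq c\min(\omega_j,1)$. Lemma \ref{heat}(c) and $v_2\le u-a$ give
\[
\omega_j-O\geq\inf_{Q_{1/4}}v_1+\inf_{Q_{1/4}}v_2\geq c\iint_{Q_1^+}(v_1+v_2)\geq c_1\min(\omega_j,1).
\]

\textit{Proof of (\ref{B}).} We rescale $Q_{r_j/2}$ by (\ref{scaling}), with $a=\inf_{Q_{r_j/2}}u$ and $M=2^{d+2}|Q_1|M_j$. The new density has integral at most $1$, and $I\le C(\omega_j+N_j)$ by (\ref{omega}). It remains to apply Lemma \ref{cacc} with a small $\delta$.

\textit{Proof of (\ref{C}).} By scaling we may assume that $r_0=1$. Lemma \ref{heat}(a) gives, in $Q_{1/4}$,
\[
m\le C\fint_{Q_1}m(1+|b|)+|\nabla\Gamma|*(m|b|\mathbf 1_{Q_1}).
\]
The average of $|\nabla\Gamma(\cdot-z')|$ over $Q_{r_{j+1}}$ is at most $Cr_i^{-d-1}$ if $z'\in Q_{r_i}\setminus Q_{r_{i+1}}$ with $i<j$, and at most $Cr_j^{-d-1}$ if $z'\in Q_{r_j}$. We conclude with H\"older's inequality, $r_i\fint_{Q_{r_i}}m|b|\le M_i^{1/\gamma}E_i^{1/\gamma'}$.
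\end{proof}

\subsection{An $\epsilon$-regularity result}
\begin{Theorem}\label{eps}
There are $\epsilon>0$ and $K>0$, depending only on $d$, $\gamma$ and $c_0$, with the following property. If $(u,m,b,F)$ is admissible in $Q_1$ and
\[
\fint_{Q_1}m\le1,\qquad\fint_{Q_1}(u+m\ell)+F(K)\le\epsilon,
\]
then $m\le K$ and $u\le1$ in $Q_{1/4}$.
\end{Theorem}
\begin{proof}
We work around a point $z\in Q_{1/2}$, with $r_0=1/2$. Then $M_0\le2^{d+2}$ and $\omega_0+E_0\le C\epsilon$. Since $f\le F(K)+mf/K$,
\begin{equation}\label{NK}
N_j\le16^{-j}\epsilon+E_j/K.
\end{equation}
Set
\[
M_*=2^{d+2}C_2+1,\qquad Y_j=\omega_j+\frac{c_1}{2C_2M_*}E_j,\qquad\theta=1-\frac{c_1}4.
\]
We fix $K\geq M_*$ so large that, whenever $M_j\le M_*$ and $\omega_j+N_j<\epsilon_0$, the inequalities (\ref{A}), (\ref{B}) and (\ref{NK}) give
\[
Y_{j+1}\le(1-\tfrac{c_1}2)Y_j+(C_2+1)N_j\le\theta Y_j+(C_2+1)16^{-j}\epsilon.
\]
These two conditions hold at the index $0$ if $\epsilon$ is small. If they hold up to the index $j$, then $Y_i\le C\epsilon\theta^i$ for $i\le j+1$, with $C$ independent of $j$ and $\epsilon$. Hence $\omega_{j+1}+N_{j+1}\le C\epsilon$, and (\ref{C}) gives $M_{j+1}\le M_*-1+C\epsilon^{1/\gamma'}$. For $\epsilon$ small, the two conditions therefore hold for every $j$.

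Letting $j\to\infty$ we find $m(z)\le M_*\le K$. Thus $f\le\epsilon$ in $Q_{1/2}$, and Lemma \ref{heat}(a) yields $u\le C\epsilon$ in $Q_{1/4}$.
\end{proof}

\begin{Rem}
Above the level $K$, nothing is required of $F$ except that it is nondecreasing. This is why no growth condition appears in the next section.
\end{Rem}

\section{Couplings of arbitrary growth}
\subsection{Construction of a weak solution}
For a pair $(u,m)$ we write $b=D_pH(x,\nabla u,m)$, and define $f$ and $\ell$ as above. We call it a weak solution of (\ref{MFG}) if $u\in L^1(0,T;W^{1,1})$ is bounded from below, $m>0$ almost everywhere, $(1+m)(1+\ell)\in L^1$, and the equations hold with their initial and terminal conditions in the sense of distributions.

Let $\chi_k$ be smooth, bounded, concave and nondecreasing, with $\chi_k(m)=m$ on $[0,k]$. The Hamiltonian $H^k=H(x,p,\chi_k(m))$ satisfies $(H1)$ with the same $c_0$ and with $F^k=F\circ\chi_k\le F$. In particular
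\begin{equation}\label{growth}
|H^k|+|D_pH^k|^{\gamma'}\le C(|p|^\gamma+F^k(m)).
\end{equation}
We use the following classical estimate \citep[Chapter V, \S3]{LSU}. If a smooth function satisfies $|v|\le A$ and $|\partial_tv+\Delta v|\le A(1+|\nabla v|^2)$, then $\nabla v$ is bounded on compact subsets in terms of $A$. On the torus the bound extends up to the terminal time if the terminal datum is smooth.

Since $F^k$ is bounded, the maximum principle and this estimate bound $u$ and $\nabla u$ for the systems with Hamiltonians $\tau H^k$, $0\le\tau\le1$. The drift is then bounded, so $\nabla u$ and $\log m$ are bounded in H\"older norm. By the Leray-Schauder theorem and Schauder estimates, the system with Hamiltonian $H^k$ has a smooth solution $(u^k,m^k)$ with $m^k>0$. We denote by $b^k$, $f^k=F^k(m^k)$ and $\ell^k$ the associated quantities.

\begin{Prop}\label{exist}
The integrals $\iint m^k\ell^k+|\nabla\log m^k|^2$ are bounded. Along a subsequence, $(u^k,m^k)$ converges to a weak solution $(u,m)$ of (\ref{MFG}). Moreover $u^k$, $m^k$, $f^k$, $m^kb^k$ and $m^k\nabla u^k$ converge in $L^1$, $\nabla u^k$ converges in $L^\gamma$ and $b^k$ converges in $L^{\gamma'}$, to the corresponding functions of $(u,m)$. All these convergences also hold almost everywhere.
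\end{Prop}
\begin{proof}
By (\ref{S1}), (\ref{S2}) and (\ref{S3}),
\[
c_0\iint m^k\ell^k\le\int u^k(0)m_0,\qquad\int u^k(t)+c_0\int_t^T\!\!\int|\nabla u^k|^\gamma\le\int u_T+\iint f^k.
\]
For every $L>0$ we have $f^k\le F(L)+m^kf^k/L$. Taking $L$ large, we see that all these integrals are bounded. The same inequality then shows that $(f^k)$ is equi-integrable. By (\ref{growth}), $(b^k)$ is bounded in $L^{\gamma'}\subset L^2$. The identity
\[
\frac d{dt}\int\log m^k=\int|\nabla\log m^k|^2+b^k\cdot\nabla\log m^k
\]
and $\int m^k=1$ now bound $\nabla\log m^k$ in $L^2$ and $\log m^k$ in $L^1$.

The functions $m^kb^k$ and $\partial_tu^k+\Delta u^k$ are bounded in $L^1$. By Duhamel's formula, $m^k$, $u^k$ and $\nabla u^k$ are relatively compact in $L^1$. Along a subsequence they converge in $L^1$ and almost everywhere, and $m>0$ almost everywhere by Fatou's lemma. The functions $m^kb^k$ and $m^k\nabla u^k$ are equi-integrable by H\"older's inequality. We check in Appendix \ref{strong} that $|\nabla u^k|^\gamma$ is equi-integrable too. The remaining claims follow from (\ref{growth}), Vitali's theorem and Fatou's lemma.
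\end{proof}

We fix this subsequence and this solution for the rest of the paper. We may also assume that $m^k\ell^k$ converges weakly to a finite measure $\mu$.

\subsection{Regular points}
We say that $z\in(0,T)\times\T^d$ is \emph{regular} if the sequences $(u^k)$ and $(m^k)$ are uniformly bounded in a neighborhood of $z$. The other points form a relatively closed set $\Sigma$.

Near a regular point, the estimate of \citep{LSU} bounds $\nabla u$, hence also $H$ and $b$. Then $\nabla u$ and $m$ are H\"older continuous, and $m>0$ by Harnack's inequality. Schauder estimates, applied to the two equations in turn, show that $u$ and $m$ are $C^\infty$ outside $\Sigma$.

Around a point $z$, we now let $M(r)$, $N(r)$, $M_j$ and $N_j$ refer to the limit $(u,m)$. With obvious notation, we set
\[
\omega_j=\limsup_k\omega_j^k,\qquad E_j=\limsup_kE_j^k,\qquad\bar M_j=\max_{i\le j}M_i.
\]
These numbers are finite by (\ref{omega}) and Proposition \ref{exist}. They still satisfy (\ref{A}), (\ref{B}) and (\ref{C}), whose right hand sides are continuous and nondecreasing.

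\begin{Prop}\label{crit}
Assume that $N(r)\to0$ as $r\to0$ at the point $z$. Then $E_j/\bar M_j\to0$. If in addition $(M_j)$ is bounded, or if $F$ grows at most polynomially, then $z$ is regular.
\end{Prop}
\begin{proof}
Let $\delta\in(0,1)$. Once $C_2N_j\le c_1\delta/2$, (\ref{A}) shows that $\omega_j$ decreases by at least $c_1\delta/2$ at each step until it is below $\delta$, and that it then remains below $\delta$. So $\omega_j\to0$. For large $j$, (\ref{B}) gives
\[
E_{j+1}/\bar M_{j+1}\le\tfrac12E_j/\bar M_j+C_2(\omega_j+N_j),
\]
hence $E_j/\bar M_j\to0$. By (\ref{C}), $\bar M_{j+1}\le C+\sum_{i\le j}\delta_i\bar M_i$ with $\delta_i\to0$, and the discrete Gronwall lemma yields $\bar M_j\le e^{o(j)}$. Under either of the two additional assumptions, it follows that $r_j^{\gamma'}F(2^{d+3}K\bar M_j)\to0$.

We rescale $(u^k,m^k,b^k,F^k)$ from $Q_{r_j/2}(z)$ by (\ref{scaling}), with $a=\inf_{Q_{r_j/2}}u^k$ and $M=2^{d+3}\bar M_j$. In view of (\ref{omega}), Theorem \ref{eps} applies for a fixed large $j$ and all large $k$. The numbers $a$ are bounded because $(u^k)$ is bounded in $L^1$. So $z$ is regular.
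\end{proof}

\subsection{The main result}
The measure $\PH^s$ is defined as the usual Hausdorff measure, with coverings by cylinders $Q_r$ of weight $r^s$. When $s\le0$, we take $\PH^s(A)=0$ to mean that $A$ is empty. We use two standard consequences of Vitali's covering lemma. If $g\in L^1$ and $s<d+2$, then
\begin{equation}\label{vitali}
r^{-s}\iint_{Q_r(z)}|g|\to0\quad\text{for $\PH^s$-almost every }z.
\end{equation}
For the finite measure $\mu$ and any $s$, $\limsup_{r\to0}r^{-s}\mu(Q_r(z))<\infty$ for $\PH^s$-almost every $z$.

Let $\mathbb W$ be the law under which the canonical process $X$ is a Brownian motion on $\T^d$, with generator $\Delta$ and uniform initial law. A Borel subset of $(0,T)\times\T^d$ is \emph{polar} if, $\mathbb W$-almost surely, the path $t\mapsto(t,X_t)$ does not meet it.

\begin{Theorem}\label{main}
Assume only $(H1)$. The weak solution $(u,m)$ of (\ref{MFG}) is $C^\infty$, with $m>0$, outside the relatively closed set $\Sigma\subset(0,T)\times\T^d$. This set is polar, and $\PH^s(\Sigma)=0$ for every $s>d+2-\gamma'$. Moreover, the equation
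\begin{equation}\label{SDE}
dX_t=-D_pH\big(X_t,\nabla u(t,X_t),m(t,X_t)\big)dt+\sqrt2\,dW_t,\qquad X_0\sim m_0,
\end{equation}
has a weak solution, with law $m(t)$ at almost every time $t$, which almost surely never meets $\Sigma$.
\end{Theorem}
\begin{proof}
Let $\Sigma_1$ be the Borel set of points where $N(r)$ does not tend to $0$. By (\ref{vitali}), $\PH^{d+2-\gamma'}(\Sigma_1)=0$. By Proposition \ref{crit}, at every point of $\Sigma_2=\Sigma\setminus\Sigma_1$,
\begin{equation}\label{sigma2}
\bar M_j\to\infty,\qquad E_j/\bar M_j\to0.
\end{equation}

\textit{The dimension of $\Sigma$.} Let $s=d+2-\gamma'+\beta$ with $\beta>0$. At $\PH^s$-almost every point, $E_j\le Cr_j^{\gamma'-d-2}\mu(Q_{2r_j})\le Cr_j^\beta$ for large $j$. Then (\ref{C}) gives $\bar M_{j+1}\le C+C\bar M_j^{1/\gamma}$, so $(\bar M_j)$ is bounded and the point is not in $\Sigma_2$.

\textit{The set $\Sigma_1$ is polar.} A Brownian path which meets $Q_r(t,x)$ lies in $B_{2r}(x)$ at time $t+r^2$ with conditional probability at least $c$. So the probability of meeting $Q_r(t,x)$ is at most $Cr^d$. Since $\gamma'\geq2$, we have $\PH^d(\Sigma_1)=0$, and the claim follows.

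\textit{The density is bounded along Brownian paths.} We use the forward-backward decomposition of Lyons and Zheng \citep{LZ}. For a smooth vector field $J$, the integral $2\int_0^t\dv J(s,X_s)ds$ is the difference between the backward and the forward It\^o integrals of $J$ along $X$. As $\mathbb W$ is invariant under time reversal, Doob's inequality gives
\[
\mathbb E_{\mathbb W}\sup_{t\le T}\Big|\int_0^t\dv J(s,X_s)ds\Big|\le C\|J\|_{L^2}.
\]
The function $w=\log m^k$ satisfies
\[
\partial_tw+\Delta w=\dv(2\nabla w+b^k)+|\nabla w|^2+b^k\cdot\nabla w.
\]
By It\^o's formula and Proposition \ref{exist}, $\mathbb E_{\mathbb W}\sup_t|\log m^k(t,X_t)|\le C$. Fatou's lemma gives
\begin{equation}\label{paths}
\operatorname*{ess\,sup}_{0<t<T}m(t,X_t)<\infty\qquad\mathbb W\text{-almost surely}.
\end{equation}

\textit{The set $\Sigma_2$ is polar.} Let $z\in\Sigma_2$. By (\ref{sigma2}) there are infinitely many $j$ with $M_{j+1}=\bar M_{j+1}$. For these $j$, we rescale $Q_{r_j}(z)$ by (\ref{scaling}) with $M=M_{j+1}$. We obtain distributional solutions $(\tilde m_j,\tilde b_j)$ of (\ref{S1}) such that
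\[
\fint_{Q_1}\tilde m_j\le1,\qquad\fint_{Q_{1/4}}\tilde m_j=1,\qquad\fint_{Q_1}\tilde m_j|\tilde b_j|\le(E_j/\bar M_j)^{1/\gamma'}\to0.
\]
By (\ref{rep}), a subsequence of $\tilde m_j$ converges in $L^1(Q_{3/4})$ to a nonnegative solution $h$ of the heat equation with $\fint_{Q_{1/4}}h=1$. Harnack's inequality gives $h\geq c$ on $Q_1^+$.

As $M_{j+1}\to\infty$, for each $L$ there is a small $r$ such that $m>L$ on half of $Q_r^+(z)$. A Brownian path started from $z$ spends an expected time at least $cr^2$ in this half, and never more than $r^2$. So it spends a positive time in $\{m>L\}$ with probability at least $c$, where $c$ depends only on $d$. Letting $L\to\infty$, we see that $m$ is essentially unbounded along this path with probability at least $c$.

If $\Sigma_2$ were not polar, Choquet's capacitability theorem would provide a compact subset which is met with positive probability. The strong Markov property at its hitting time would then contradict (\ref{paths}).

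\textit{The trajectories.} The law of the diffusion with drift $-b^k$ and initial law $m_0$ has marginals $m^k(t)$. Its density with respect to $\mathbb W$ is
\[
Z^k=m_0(X_0)\exp\Big(-\frac12\int_0^Tb^k(t,X_t)\cdot dX_t-\frac14\int_0^T|b^k(t,X_t)|^2dt\Big).
\]
Since $b^k\to b$ in $L^2$, $Z^k$ converges in probability to the same expression $Z$ written with $b$. The entropy $\mathbb E_{\mathbb W}[Z^k\log Z^k]=\int m_0\log m_0+\frac14\iint m^k|b^k|^2$ is bounded, so the convergence holds in $L^1(\mathbb W)$. Thus $Z\mathbb W$ is a probability with marginals $m(t)$, and it solves (\ref{SDE}) by Girsanov's theorem. Being absolutely continuous with respect to $\mathbb W$, it gives no mass to the paths which meet $\Sigma$.
\end{proof}

\begin{Rem}
The feedback in (\ref{SDE}) is therefore smooth in a neighborhood of almost every trajectory, during the whole interval $(0,T)$. When weak solutions are unique, as in the monotone setting of \citep{Por15}, our statements concern the only weak solution. Uniqueness is not used in the proofs.
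\end{Rem}

\section{Couplings of polynomial growth}
In this section we assume that $F(m)\le C(1+m^\alpha)$ for some $\alpha>0$, and we set
\[
s_*=\gamma'\Big(1+\frac1\alpha\Big)>2.
\]

\subsection{The size of the singular set}
\begin{Theorem}\label{poly}
A point $z$ is regular if and only if $r^{\gamma'}\fint_{Q_r(z)}F(m)\to0$ as $r\to0$. Moreover $\PH^{d+2-s_*}(\Sigma)=0$.
\end{Theorem}
\begin{proof}
The condition is sufficient by Proposition \ref{crit}, and it is necessary because $m$ is bounded near a regular point. With $q=1+1/\alpha$, we have $f^q\le C(1+m)f\in L^1$ and $N(r)^q\le Cr^{s_*-d-2}\iint_{Q_r}f^q$. We conclude by (\ref{vitali}).
\end{proof}

\begin{Rem}
The codimension $s_*$ is the natural limit of the inequalities (\ref{S1})--(\ref{S3}). Let $\gamma=2$, let $n$ be an integer with $s_*<n\le d$, and write $x'=(x_1,\dots,x_n)$. For $c_0$ small, the functions
\[
u=-\log|x'|,\quad m=|x'|^{-2/\alpha},\quad b=-\nabla\log m,\quad F(m)=(n-1)m^\alpha
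\]
satisfy these inequalities with $m\ell\in L^1_{loc}$, and they are singular on a set of codimension $n$. We do not claim that they solve a system with a convex Hamiltonian.
\end{Rem}

\subsection{The effect of monotonicity}
The uniqueness condition of Lions, recalled in \citep{BLL}, is the nonnegativity of the quadratic form
\[
\mathcal Q_m(\xi,\eta)=mD^2_{pp}H\xi\cdot\xi+m\,\eta\,D^2_{pm}H\cdot\xi-D_mH\,\eta^2,\qquad(\xi,\eta)\in\R^d\times\R.
\]
We use a strict version of it, together with usual conditions on the dependence in $x$. The hypothesis $(H2)$ consists of the following, for some $c,C>0$:
\begin{itemize}
\item $\mathcal Q_m(\xi,\eta)\geq c\,m(1+|p|)^{\gamma-2}|\xi|^2+c\,\mathbf 1_{m\geq1}m^{\alpha-1}\eta^2$;
\item $D^2_{xm}H=0$, $|D^2_{xp}H|\le C(1+|p|)^{\gamma-1}$ and $|D^2_{xx}H|\le C(1+|p|)^\gamma$.
\end{itemize}
It holds for the examples given after $(H1)$ when $F(m)=m^\alpha$.

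\begin{Theorem}\label{mono}
If $(H2)$ holds, then $\PH^{d-s_*}(\Sigma)=0$.
\end{Theorem}
\begin{proof}
We begin with the second order estimate of \citep{LL07}. We have $D_mH\le0$ and $m\chi_k'\le\chi_k$. So the form $\mathcal Q^k$ associated with $H^k$ satisfies
\[
\mathcal Q^k_m(\xi,\eta)\geq\frac m{\chi_k(m)}\mathcal Q_{\chi_k(m)}(\xi,\chi_k'(m)\eta)\geq c\,m(1+|p|)^{\gamma-2}|\xi|^2+c\,\mathbf 1_{1\le m\le k}m^{\alpha-1}\eta^2.
\]
We differentiate both equations in $x_i$ and compute $\frac d{dt}\int\partial_iu^k\,\partial_im^k$. After integrating by parts, we find
\[
\begin{aligned}
\iint\mathcal Q^k_{m^k}(\nabla\partial_iu^k,\partial_im^k)={}&\int m^k(T)\partial_{ii}u_T-\int u^k(0)\partial_{ii}m_0\\
&-\iint m^k\big(D^2_{x_ix_i}H+2D^2_{x_ip}H\cdot\nabla\partial_iu^k\big).
\end{aligned}
\]
The first two terms are bounded. By Young's inequality, the last one is at most half of the left hand side plus $C\iint m^k(1+|\nabla u^k|)^\gamma$, which is bounded. We pass to the limit in the gradients of the truncations $\min(\max(m^k,1),L)^{(\alpha+1)/2}$, and then let $L\to\infty$. This shows that $g=\max(m,1)^{(\alpha+1)/2}$ satisfies $\nabla g\in L^2$. Since $\int m(t)=1$, Poincar\'e's inequality also gives $g\in L^2$.

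Set $A(r)=r^{s_*}\fint_{Q_r(z)}g^2$. At almost every time,
\[
\int_{B_{\theta r}}g^2\le2\theta^d\int_{B_r}g^2+Cr^2\int_{B_r}|\nabla g|^2.
\]
Integrating in time, we obtain
\[
A(\theta r)\le2\theta^{s_*-2}A(r)+C_\theta\,r^{s_*-d}\iint_{Q_r(z)}|\nabla g|^2.
\]
As $s_*>2$, we can fix $\theta$ such that $2\theta^{s_*-2}\le1/2$. By (\ref{vitali}), $A(r)\to0$ for $\PH^{d-s_*}$-almost every $z$. Since $N(r)\le CA(r)^{\alpha/(\alpha+1)}$, these points are regular.
\end{proof}

\begin{Rem}
For a uniformly convex $H_0$ with bounded Hessian and $F(m)=m$, the theorem gives $\PH^{d-4}(\Sigma)=0$. In general it shows that the solution is smooth in all of $(0,T)\times\T^d$ as soon as $(d-\gamma')\alpha\le\gamma'$. For $\gamma=2$ this is the range (\ref{CGrange}) together with its endpoint. For $\gamma<2$ it is strictly larger than (\ref{CGrange}), and it contains every $\alpha$ when $\gamma'\geq d$.
\end{Rem}

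\subsection{Singularities and the value function}
\begin{Theorem}\label{value}
Assume also that $m^\alpha\le C(1+F(m))$. Then a point is regular if and only if $u$ is essentially bounded in a neighborhood of it. In particular, if $u$ is bounded then $\Sigma$ is empty.
\end{Theorem}
\begin{proof}
Let $u$ be bounded near $z$, so that $\psi'(u)\geq c$ there. By Theorem \ref{poly}, we have to show that $N(r)\to0$. Passing to the limit in (\ref{S5}), we get
\begin{equation}\label{super}
(-\partial_t-\Delta)\psi(u)\geq c\ell-C\quad\text{near }z.
\end{equation}
Testing with a cut-off function gives $r^2\fint_{Q_r}\ell\le C$ for small $r$. This ends the proof if $\gamma<2$.

Let $\gamma=2$. We set $\tilde m_r=r^{2/\alpha}m(z+(r^2t,rx))$ and $\tilde b_r=rb(z+(r^2t,rx))$, so that $\tilde b_r$ is bounded in $L^2(Q_1)$. By (\ref{super}) and (\ref{rep}), the potential $\check\Gamma*(f\mathbf 1_{Q_{r_0}})$ is essentially bounded near $z$ for $r_0$ small. By Fatou's lemma it is finite at $z$. As $\check\Gamma(z-\cdot)\geq cr^{-d}$ on $Q_r^+(z)$, we deduce that $r^2\fint_{Q_r^+}f\to0$. Thus
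\begin{equation}\label{future}
\iint_{Q_1^+}\tilde m_r^\alpha\to0.
\end{equation}

We carry this information to earlier times with Moser's logarithmic test function. For a cut-off function $\zeta(x)$ and $\delta>0$, every smooth positive solution of (\ref{S1}) satisfies
\[
\frac d{dt}\int\zeta^2\log(1+m/\delta)\geq-C\int\big(|\nabla\zeta|^2+\zeta^2|b|^2\big).
\]
This inequality passes to the limit by Proposition \ref{exist}. Applied to $\tilde m_r$, it gives
\[
\iint_{Q_{1/4}}\log(1+\tilde m_r/\delta)\le C+C\iint_{Q_1^+}\log(1+\tilde m_r/\delta),
\]
with $C$ independent of $\delta$ and $r$. The last integral tends to $0$ by (\ref{future}). Since $\delta$ is arbitrary, $\tilde m_r\to0$ in measure on $Q_{1/4}$.

It remains to bound $\tilde m_r$ in $L^{\alpha+1}$. Because $\psi$ is concave, (\ref{locen}) holds for the approximations with $\psi(u^k)$ in place of $u$ and $\psi'(u^k)\ell^k$ in place of $\ell$. We pass to the limit, take for $\eta$ the square of a cut-off function, and use Young's inequality. This gives $r^2\fint_{Q_{r/2}}m\ell\le C\fint_{Q_r}m$. Hence $A(r)=\fint_{Q_1}\tilde m_r^{\alpha+1}$ satisfies $A(r/2)\le CA(r)^{1/(\alpha+1)}$, and so it is bounded as $r\to0$. It follows that $\iint_{Q_{1/4}}\tilde m_r^\alpha\to0$, and therefore $N(r)\to0$.
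\end{proof}

\appendix
\section{Some facts on the heat equation}
The following statements are classical. We include their short proof in the form we use.

\begin{Lemma}\label{heat}
Let $0<s<s'\le1$, and let $0\le\zeta\le1$ be a cut-off function supported in $Q_{s'}$ and equal to $1$ near $\overline{Q_s}$. There is a bounded linear map $\mathcal R:L^1(Q_{s'})\to C^1(\overline{Q_s})$, whose values solve the heat equation, such that
\begin{equation}\label{rep}
w=\mathcal Rw+\Gamma*\big(\zeta(\partial_tw-\Delta w)\big)\quad\text{in }Q_s.
\end{equation}
With $L^1$ norms and convolutions taken over $Q_{s'}$, the following hold.
\begin{itemize}
\item[(a)] If $\partial_tw-\Delta w\le g+\dv J$, then in $Q_s$
\[
w\le C(\|w\|_{L^1}+\|J\|_{L^1})+\Gamma*|g|+|\nabla\Gamma|*|J|.
\]
The last two terms have $L^\sigma(Q_s)$ norm at most $C(\|g\|_{L^1}+\|J\|_{L^1})$.
\item[(b)] $\|\nabla w\|_{L^1(Q_s)}\le C(\|w\|_{L^1}+\|\partial_tw-\Delta w\|_{L^1})$.
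\end{itemize}
The same is true for $-\partial_t-\Delta$, with $\check\Gamma$ in place of $\Gamma$. Finally,
\begin{itemize}
\item[(c)] if $v\geq0$ is continuous and $-\partial_tv-\Delta v\geq0$ in $Q_1$, then $\inf_{Q_{1/4}}v\geq c\iint_{Q_1^+}v$.
\end{itemize}
\end{Lemma}
\begin{proof}
Duhamel's formula for $\zeta w$ gives (\ref{rep}) with
\[
\mathcal Rw=\Gamma*\big(w(\partial_t\zeta+\Delta\zeta)-2\dv(w\nabla\zeta)\big).
\]
The derivatives of $\zeta$ vanish near $\overline{Q_s}$, so this operator has a smooth kernel. Statements (a) and (b) follow, because $\Gamma\geq0$ and because $\Gamma$ and $\nabla\Gamma$ are locally in $L^\sigma$, as $\sigma<\frac{d+2}{d+1}$. For (c), we bound $v$ from below using the Dirichlet heat kernel of $B_{3/4}$ from each time $t\in(\frac14,\frac12)$, and integrate in $t$.
\end{proof}

\section{Strong convergence of the gradients}\label{strong}
We complete the proof of Proposition \ref{exist} by showing that $|\nabla u^k|^\gamma$ is equi-integrable. The argument is known \citep{Por99,Por15} and relies on the time regularization of Landes \citep{Lan}. Recall that $u^k\geq0$, that $f^k\to f$ in $L^1$, and that
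\[
c_0|\nabla u^k|^\gamma-f^k\le\partial_tu^k+\Delta u^k\le C_1|\nabla u^k|^\gamma.
\]
We fix $L>\max u_T$.

\subsection{The case $\gamma<2$}
We multiply the first inequality by $\min(u^k,L)$, and then by nondecreasing approximations of $\mathbf 1_{u^k>L}$. This gives
\[
\iint_{u^k\le L}|\nabla u^k|^2\le CL,\qquad c_0\iint_{u^k>L}|\nabla u^k|^\gamma\le\iint_{u^k>L}f^k.
\]
The last integral tends to $0$ as $L\to\infty$, uniformly in $k$. Since $\gamma<2$, the claim follows.

\subsection{The case $\gamma=2$}
Now $u^k\rightharpoonup u$ in $L^2(0,T;H^1)$. It is enough to show that $\Lambda=\limsup_k\iint|\nabla u^k|^2-\iint|\nabla u|^2$ vanishes.

Let $\varphi_n$ solve $\partial_t\varphi_n=n(\varphi_n-u)$ with $\varphi_n(T)=u_T$. Then $\varphi_n\to u$ in $L^2(0,T;H^1)$. Set $\varphi=\min(\varphi_n,L)$ and
\[
\Theta=\psi'+c_0\psi_+-C_1\psi_-.
\]
One checks that $c_0/C_1\le\Theta\le1$ and $\Theta(0)=\psi'(0)=1$. We test the equation of $u^k$ with the bounded function $\psi(u^k-\varphi)$. The term containing $\partial_t(u^k-\varphi)$ has a favorable sign, so
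\[
\iint\Theta\,|\nabla u^k|^2\le\iint\psi'\,\nabla u^k\cdot\nabla\varphi+f^k\psi_++\psi\,\partial_t\varphi,
\]
where $\Theta$, $\psi$ and $\psi'$ are evaluated at $u^k-\varphi$.

We let $k\to\infty$, and apply Fatou's lemma to $(\Theta-c_0/C_1)|\nabla u^k|^2$. The last term tends to $-n\iint_{\varphi_n<L}(u-\varphi_n)\psi(u-\varphi_n)\le0$. We then let $n\to\infty$, so that $\varphi\to\min(u,L)$ in $L^2(0,T;H^1)$. We obtain
\[
\frac{c_0}{C_1}\Lambda+\iint_{u<L}|\nabla u|^2\le\iint_{u<L}|\nabla u|^2+\iint_{u>L}f.
\]
Letting $L\to\infty$ gives $\Lambda=0$.

\end{document}
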